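\documentclass[11pt,reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[a4paper,margin=29mm]{geometry}
\usepackage[colorlinks=true,linkcolor=black,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Sph}{\mathbb S}
\newcommand{\B}{\mathbb B}
\newcommand{\Ar}{\mathcal A}
\newcommand{\En}{\mathcal E}
\newcommand{\Sol}{\mathcal S}
\newcommand{\Q}{\mathcal Q}
\newcommand{\K}{\mathcal K}
\newcommand{\eps}{\varepsilon}
\newcommand{\SO}{\mathrm{SO}(3)}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\nul}{nul}
\DeclareMathOperator{\Ric}{Ric}
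\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\arcosh}{arcosh}

\title{Counting free boundary minimal surfaces of genus zero}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We count, with signs, all embedded free-boundary minimal surfaces of genus zero in the unit ball. With $b\geq3$ labelled boundary components, and up to rotation, their number is $(b-3)!$. This proves, for the Morse index of area, a mass formula conjectured by Chen and Osting. The same count holds in spherical caps and in the hemisphere, where it applies to closed minimal surfaces in $\Sph^3$ of every genus at least two.
\end{abstract}

\maketitle

\section{Introduction}

The embedded free-boundary minimal surfaces of genus zero in the unit ball are now classified when they have one or two boundary components. They are the equatorial disc, by Nitsche \cite{N}, and the critical catenoid, by Parise and Zhu \cite{PZ} and independently Chodosh and Gianocca \cite{CG}. With more boundary components there are many examples \cite{FS,FPZ,KKMS}, and the computations of Chen and Osting \cite{CO} suggest that no list of them should be expected. Chen and Osting conjectured instead that these surfaces obey an exact signed count. We prove such a count for every number of boundary components.

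\begin{theorem}\label{thm:main}
Let $b\geq3$. The space of properly embedded free-boundary minimal surfaces in $\overline{\B^3}$ of genus zero with $b$ labelled boundary components, taken modulo $\SO$, has degree $(b-3)!$.

In particular, if all these surfaces are nondegenerate, then they form finitely many congruence classes $[\Sigma]$, and
\begin{equation}\label{eq:mass}
 \sum_{[\Sigma]}\frac{(-1)^{\ind\Sigma}}{|G_\Sigma|}=\frac1{2b(b-1)(b-2)}.
\end{equation}
\end{theorem}

Here $\ind\Sigma$ is the Morse index of area and $G_\Sigma\subset\mathrm O(3)$ is the symmetry group of the unlabelled surface. We call $\Sigma$ \emph{nondegenerate} if its only Jacobi fields come from rotations. The degree is that of White \cite{W1,W2}. It counts nondegenerate surfaces with the sign $(-1)^{\ind\Sigma}$, and it is defined without any nondegeneracy assumption; see Section~\ref{sec:degree}. No symmetry is assumed.

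Free-boundary degree theory was developed by M\'aximo, Nunes and Smith \cite{MNS}, who treated discs and annuli in convex bodies. For $b\geq3$ the ordinary degree carries no information, because every orbit of $\SO$ has Euler characteristic zero. Theorem~\ref{thm:main} computes the invariant that remains after dividing by rotations.

\subsection{The signed count}

Chen and Osting regard these surfaces as critical points of the normalised first Steklov eigenvalue, as \cite{CG} permits. Their Conjecture~1.1 uses the number $i$ of directions in which that eigenvalue increases, which they compute numerically, and has a factor $(-1)^{b-1}$ on the right-hand side. It becomes \eqref{eq:mass} under the expected relation $i=3b-3-\ind\Sigma$. We work with the index of area throughout, and neither use nor prove this relation. They verified their count numerically for $3\leq b\leq10$, and found twenty-two further surfaces because it failed without them.

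As an illustration, the equatorial $b$-gon, the tetrahedron, the square pyramid and the triangular bipyramid give the identities
\[
 \tfrac1{12}=\tfrac1{12},\qquad \tfrac1{16}-\tfrac1{24}=\tfrac1{48},\qquad \tfrac1{20}-\tfrac18+\tfrac1{12}=\tfrac1{120}
\]
for $b=3,4,5$, if the corresponding surfaces have their expected indices.

\subsection{Thin cones and the logarithmic energy}

For $0<\alpha\leq1$, give $M=\Sph^2\times(-\infty,0]$ the metric
\begin{equation}\label{eq:cone}
 g_\alpha=e^{2\alpha t}(g_0+dt^2),
\end{equation}
where $g_0$ is the unit round metric. This is a truncated cone over a sphere of radius $\alpha$, and for $\alpha=1$ it is the punctured unit ball. Let $\Sol_\alpha$ be the set of compact free-boundary minimal surfaces in this cone that are graphs over the complement of $b$ labelled disjoint discs $D_i\subset\Sph^2$. The centres of the discs define a map $P$ to the space $\Conf_b$ of $b$ distinct labelled points of $\Sph^2$. The logarithmic energy on this space is
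\[
 \En(p)=-\sum_{i<k}\log|p_i-p_k|.
\]
Its critical set is compact. Fix a sublevel set $\K=\{\En\leq c\}$ with $c$ greater than every critical value.

\begin{theorem}\label{thm:thin}
Let $b\geq3$ and put $\eps=4\alpha/b$. For small $\alpha$ there is a smooth $\SO$-invariant function $F_\alpha$ on $\K$ such that, uniformly as $\alpha\to0$,
\begin{equation}\label{eq:dF}
 dF_\alpha=-2\pi\eps^2\bigl(d\En+o(1)\bigr).
\end{equation}
The map $P$ is a bijection from $\Sol_\alpha$ onto the critical set of $F_\alpha$, and at corresponding points
\begin{equation}\label{eq:index}
 \ind\Sigma=b+\ind F_\alpha,\qquad \nul\Sigma=\nul F_\alpha.
\end{equation}
\end{theorem}

A resemblance between genus-zero surfaces in the ball and equilibrium configurations of charges was observed numerically in \cite{OKO}, and derived formally for large $b$ in \cite{CO}. In thin cones it becomes an exact correspondence for each fixed $b$.

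\subsection{Outline of the argument}

We deform the ball through the cones \eqref{eq:cone}. Every surface in Theorem~\ref{thm:main} is a radial graph with convex boundary curves, by Kusner and McGrath \cite{KM}; this is also the starting point of \cite{PZ}. The maximum principle preserves that property along the deformation. In Section~\ref{sec:compact} we show that the graphs stay away from the vertex and form a compact family, so that their degree is independent of $\alpha$.

In a thin cone the boundary has length at most $8\pi\alpha$. Section~\ref{sec:thin} deduces that \emph{every} solution is a nearly horizontal sphere, joined to $\partial M$ by $b$ well-separated half-catenoids of nearly equal size. Section~\ref{sec:reduction} shows that there is exactly one such surface which is stationary with prescribed centres. Its area is $F_\alpha$. In Section~\ref{sec:count} each neck contributes one to the index, and the Poincar\'e--Hopf theorem on $\Conf_b/\SO$ completes the count. The use of Green's functions and forces to describe small necks follows the gluing literature, notably Traizet \cite{T} and Kapouleas \cite{K}.

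\subsection{Spherical caps and closed surfaces}

The deformation can also be continued from the ball to the hemisphere.

\begin{theorem}\label{thm:caps}
Theorem~\ref{thm:main} holds in every closed geodesic ball of $\Sph^3$ of radius $0<\vartheta\leq\pi/2$.
\end{theorem}

\begin{corollary}\label{cor:closed}
Let $g\geq2$. Consider the closed embedded minimal surfaces of genus $g$ in $\Sph^3$ that are symmetric across a fixed equator and meet it in $g+1$ curves. If their even Jacobi fields all come from rotations, then
\[
 \sum_{[\Sigma]}\frac{(-1)^{\ind^+\Sigma}}{|G_\Sigma|}=\frac1{2(g+1)g(g-1)}.
\]
Here $\ind^+$ is the index on even functions, and classes and symmetry groups are taken in the group $\mathrm O(3)$ that fixes both poles.
\end{corollary}

\begin{remark}
A signed count falls short of a classification. For $b=3$ the degree is one, but uniqueness follows only if every solution is nondegenerate with even index, and we do not prove this. Nor do we prove the index bound that forms the second half of \cite[Conjecture~1.1]{CO}. The method says nothing about the Fraser--Li eigenvalue conjecture in positive genus.
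\end{remark}

\section{Preliminaries and notation}

Throughout, $b\geq3$ is fixed and constants may depend on it.

\subsection{Cones and caps}

Write $(x,t)$ for points of $M$ and $\bar g=g_0+dt^2$. We use the metrics $e^{2\psi(t)}\bar g$ with
\begin{equation}\label{eq:psi}
 \psi=\alpha t\quad(0<\alpha\leq1)\qquad\text{or}\qquad
 \psi=t+\log\frac{1+q}{1+qe^{2t}}\quad(0\leq q\leq1).
\end{equation}
The second is a rescaled spherical cap of radius $2\arctan\sqrt q$ with its centre removed. Both $\alpha=1$ and $q=0$ give the punctured unit ball, via $(x,t)\mapsto e^tx$. In all cases $0\leq\psi'\leq1$.

Area in this metric is denoted by $\Ar$. For a surface with $\bar g$-unit normal $N$, set
\[
 u=\bar g(N,\partial_t).
\]
A graph $t=y(x)$ is minimal exactly when
\begin{equation}\label{eq:graph}
 \diver\frac{\nabla y}W=\frac{2\psi'(y)}W,\qquad W=\sqrt{1+|\nabla y|^2}.
\end{equation}
In a cone, this is equivalent to
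\begin{equation}\label{eq:graph2}
 \Delta y=2\alpha+W^{-2}\,\nabla^2y(\nabla y,\nabla y).
\end{equation}
The cone has $\Ric=(1-\alpha^2)g_0\geq0$, and its boundary has principal curvatures $\alpha$. The second variation of area there is
\begin{equation}\label{eq:Q}
 \Q(\phi)=\int_\Sigma\bigl(|\nabla\phi|^2-V\phi^2\bigr)-\alpha\int_{\partial\Sigma}\phi^2,
\end{equation}
where $V\geq0$ is the sum of $|A|^2$ and the normal Ricci curvature. Since $\partial_t$ generates homotheties of $g_\alpha$, the function $e^{\alpha t}u$ solves $(\Delta_\Sigma+V)\phi=0$.

\subsection{Graphical surfaces}

Let $\Sol(\psi)$ be the set of compact, connected, properly embedded free-boundary minimal surfaces in $(M,e^{2\psi}\bar g)$ that have genus zero, have labelled boundary curves $\Gamma_1,\dots,\Gamma_b$, and satisfy $u\geq0$ for a choice of $N$. The next lemma shows that $\Sol_\alpha=\Sol(\alpha t)$. Its covering argument is the one in \cite[Sections~8 and~9]{PZ}.

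\begin{lemma}\label{lem:graph}
If $\Sigma\in\Sol(\psi)$, then $u>0$ in the interior and $\partial_\eta u<0$ on $\partial\Sigma$, where $\eta$ is the outward conormal. The curves $\Gamma_i$ bound disjoint closed convex discs $D_i\subset\Sph^2$, and $\Sigma$ is a graph over $\Omega=\Sph^2\setminus\bigcup\Int D_i$.
\end{lemma}

\begin{proof}
The $\bar g$-mean curvature of $\Sigma$ is $2\psi'u$. Differentiating this equation under vertical translation gives a linear homogeneous elliptic equation for $u$. We have $u=0$ on $\partial\Sigma$ and $u=1$ at a lowest point. The first assertion follows from the strong maximum principle and Hopf's lemma.

Let $\mathrm{II}$ be the second fundamental form for $\bar g$. On the boundary $\eta=\partial_t$ and $\mathrm{II}$ is trace-free. Hence, for a unit boundary tangent $T$,
\[
 \mathrm{II}(\eta,\eta)=-\partial_\eta u>0,\qquad \mathrm{II}(T,T)<0.
\]
So $\Gamma_i$ bounds a strictly convex disc $D_i$, out of which $N$ points. At depth $s$ the surface is displaced in the direction $N$ by $\frac12\mathrm{II}(\eta,\eta)s^2+O(s^3)$. The vertical projection therefore maps a collar of $\Gamma_i$ homeomorphically onto an outer collar of $D_i$. It is a local diffeomorphism in the interior. Attaching the discs $D_i$ to $\Sigma$ gives a local homeomorphism from a sphere to $\Sph^2$, which must be a homeomorphism.
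\end{proof}

In particular, the condition $u\geq0$ is both open and closed among free-boundary minimal surfaces, also when $\psi$ varies. The \emph{centres} of $\Sigma$ are
\[
 P_i(\Sigma)=\Bigl|\int_{D_i}x\Bigr|^{-1}\int_{D_i}x .
\]
By convexity $P_i(\Sigma)\in D_i$, so the centres are distinct.

\begin{lemma}\label{lem:all}
In the ball, and in a cap of radius at most $\pi/2$, every properly embedded free-boundary minimal surface of genus zero with $b$ labelled boundary components belongs to $\Sol(\psi)$.
\end{lemma}

\begin{proof}
For the ball this is \cite[Corollary~4.2]{KM}, and the argument is the same in a cap. A totally geodesic disc through the centre cuts $\Sigma$ into exactly two pieces. This is proved in \cite{LM} for the ball and in \cite[Corollary~3.6]{NZ} for caps; for the hemisphere, apply \cite{R} to the doubled surface.

Suppose that $\Sigma$ passes through the centre, or that $u=0$ at an interior point. The totally geodesic disc tangent to $\Sigma$ there contains the centre. Its defining linear function changes sign at least four times around the point. On a planar surface its positive and negative sets cannot then both be connected, a contradiction.
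\end{proof}

\begin{lemma}\label{lem:bounds}
Let $\Sigma\in\Sol(\psi)$ be the graph of $y$, and put $a=\sup\psi'$. For every interval $I$,
\begin{equation}\label{eq:flux}
 |\partial\Sigma|\leq8\pi a,\qquad \int_{\{y\in I\}}\frac{|\nabla y|^2}W\leq8\pi a\,|I|.
\end{equation}
The $\bar g$-area of $\Sigma$ in a $\bar g$-ball of radius $r\leq1$ is at most $Cr^2$. In the metric $e^{2\psi}\bar g$ we have $\int_\Sigma|A|^2\leq C$.
\end{lemma}

\begin{proof}
The field $\nabla y/W$ is the outward unit normal along $\partial\Omega$. Integrating \eqref{eq:graph} over $\Omega$ gives the first bound. Integrating it over $\{y<s\}$ and using the coarea formula gives the second.

For the area near $(x_0,t_0)$, test \eqref{eq:graph} with $\zeta\cdot\min\{(y-t_0+r)_+,2r\}$, where $\zeta$ is a standard cutoff on $B_{2r}(x_0)$. Each convex curve $\Gamma_i$ has length at most $Cr$ in this disc. We obtain $\int|\nabla y|^2/W\leq Cr^2$ over $B_r(x_0)\cap\{|y-t_0|<r\}$. Now use $W\leq1+|\nabla y|^2/W$.

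Let $\kappa$ be the ambient sectional curvature of $T\Sigma$. The Gauss equation and the Gauss--Bonnet theorem give
\[
 \tfrac12\int_\Sigma|A|^2=\int_\Sigma\kappa+\psi'(0)|\partial\Sigma|+2\pi(b-2).
\]
In a cone, $\int_\Sigma\kappa=(1-\alpha^2)\int_\Omega W^{-1}\leq4\pi$. In a cap $\kappa\leq1$, and $\Ar(\Sigma)\leq C$ by the local area bound.
\end{proof}

\subsection{The degree}\label{sec:degree}

We use the construction of \cite{W1,W2,MNS}, with perturbations that respect the action of $\SO$. This action is free on labelled surfaces near $\Sol(\psi)$, because a rotation that fixes three distinct centres is the identity.

Suppose that $\Sol(\psi)$ is compact. Let $\mathsf m(\Sigma)$ record the integrals over each $D_i$ of all polynomials of degree at most $k$, where $k\geq1$. This is an equivariant map to a finite-dimensional space, and $\SO$ acts freely near its image. A nonzero Jacobi field satisfying the Robin condition has nonzero boundary values, by unique continuation. By compactness we may therefore take $k$ so large that $d\mathsf m$ is injective on the kernel of the second variation at every $\Sigma\in\Sol(\psi)$.

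Choose a finite-dimensional space of invariant functions $f$ whose differentials span the annihilators of the orbits along $\mathsf m(\Sol(\psi))$. Consider pairs $(f,[\Sigma])$ with $f$ small and $\Sigma$ a critical point of $\Ar+f\circ\mathsf m$ near $\Sol(\psi)$. By the implicit function theorem these form a finite-dimensional manifold, which projects properly to a neighbourhood of $f=0$. At a regular value $f$ there are finitely many critical orbits, all nondegenerate, and we set
\[
 \deg\Sol(\psi)=\sum(-1)^{\ind}.
\]
The usual cobordism argument shows that this is independent of the choices. It also shows that the degree is constant along a path of metrics over which the union of the sets $\Sol(\psi)$ is compact. If $\Sol(\psi)$ is nondegenerate, one may take $f=0$.

\section{Compactness in cones}\label{sec:compact}

We need the following standard local result. It is the argument of Choi and Schoen \cite{CS}, adapted to free boundaries by Fraser and Li \cite[Sections~4--6]{FL} using the regularity theory of \cite{GJ}. See also \cite{ACS}, and \cite{MNS} for varying metrics.

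\begin{proposition}[Local compactness]\label{prop:local}
Let $h_j\to h$ be metrics converging smoothly on compact subsets of a simply connected three-manifold $Z$ with boundary. Assume that $\partial Z$ is strictly convex for $h$, or that $(Z,h)$ is a Euclidean half-space or a round hemisphere. Let $\Sigma_j$ be properly embedded free-boundary minimal surfaces for $h_j$, with locally bounded area and bounded $\int|A|^2$.

Then a subsequence converges to a smooth embedded minimal surface, locally in the Hausdorff sense, and smoothly with finite multiplicity away from a finite set. Each component of the limit is properly embedded with free boundary, or is the totally geodesic boundary $\partial Z$. Near a properly embedded component of multiplicity one, the convergence is smooth everywhere. A properly embedded component of higher multiplicity is stable.
\end{proposition}

Suppose that the $\Sigma_j$ are graphs as in Lemma~\ref{lem:graph}. Each bounds the region above it, so adjacent sheets over a limit component have opposite normals. Since $u\geq0$ on both sheets,
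\begin{equation}\label{eq:vertical}
 u\equiv0\quad\text{on every component of multiplicity at least two.}
\end{equation}

\begin{proposition}\label{prop:compact}
If $\alpha_j\to\alpha>0$ and $\Sigma_j\in\Sol_{\alpha_j}$, then a subsequence converges smoothly to a surface in $\Sol_\alpha$. Consequently $\deg\Sol_\alpha$ is independent of $\alpha\in(0,1]$.
\end{proposition}

\begin{proof}
Apply Proposition~\ref{prop:local} in $M$, using Lemma~\ref{lem:bounds}. A limit component with $u\equiv0$ is a cylinder $S_e=\{x\cdot e=0\}\times(-\infty,0]$ over a great circle. We first exclude such cylinders.

The field $\nabla(x\cdot e)$ is tangent to $\partial M$, and its tangential $\bar g$-divergence is $-(x\cdot e)(1+u^2)$. Every limit component $S$ therefore satisfies
\[
 \int_S e^{2\alpha t}(x\cdot e)(1+u^2)\,dA_{\bar g}=0;
\]
the weight and the area bound justify cutting off at $t=-\infty$. Thus every component meets $S_e$. If $S_e$ occurs in the limit, it is the whole limit. It cannot have multiplicity one, since smooth convergence near $\partial M$ would give $b=1$. It cannot have higher multiplicity either, because it is unstable: the functions $(1+t/T)_+$ have Dirichlet energy $O(1/T)$, so \eqref{eq:Q} is negative for large $T$.

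By \eqref{eq:vertical} and the maximum principle, every component $S$ has multiplicity one and $u>0$ in its interior. Suppose that $S$ is noncompact. The function $\phi=e^{\alpha t}u$ is superharmonic on $S$ and tends to zero as $t\to-\infty$. Choose $t_0<0$ with $S\cap\{t=t_0\}\neq\varnothing$, and let $c>0$ be the minimum of $\phi$ on this set. Then $(c-\phi)_+$ is bounded and subharmonic on $S\cap\{t\leq t_0\}$ and vanishes at $t=t_0$. The $\bar g$-area of $S$ grows at most linearly in $|t|$. Caccioppoli's inequality with the cutoffs $(1+t/T)_+$ shows that $(c-\phi)_+$ is locally constant, hence zero. This contradicts $\phi\to0$.

All components are therefore compact. Since $\Sigma_j$ is connected and meets $\partial M$, it converges smoothly to one of them, and this limit has $u\geq0$.
\end{proof}

\section{Surfaces in thin cones}\label{sec:thin}

From now on $\eps=4\alpha/b$. Given points $p_i\in\Sph^2$, let $r_i$ be the geodesic distance from $p_i$, and set
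\[
 \rho=\min_i r_i,\qquad G_i(x)=\log|x-p_i|.
\]
Then $\Delta G_i=2\pi\delta_{p_i}-\frac12$. The \emph{unit half-catenoid} is
\begin{equation}\label{eq:cat}
 (\cosh s\cos\theta,\ \cosh s\sin\theta,\ -s),\qquad s\geq0.
\end{equation}

\subsection{Potentials and forces}

\begin{lemma}\label{lem:potential}
Let at most $b$ points $p_i$ be given. Suppose that $z\in C^2(\Sph^2)$ satisfies $|\Delta z-\kappa|\leq\Lambda\eps^2(\rho+\eps)^{-3}$ for a constant $\kappa$. Then there are constants $c$ and $m_i$, with $\sum m_i=2\kappa$ and $|m_i|\leq C\Lambda\eps$, such that
\begin{align}
 \Bigl|z-c+\sum m_i\log(r_i+\eps)\Bigr|&\leq C\Lambda\eps,\label{eq:pot}\\
 \Bigl|\nabla z+\sum m_i\nabla G_i\Bigr|&\leq C\Lambda(\eps/\rho)^{3/2}\qquad\text{for }\rho\geq\eps.\label{eq:potgrad}
\end{align}
\end{lemma}

\begin{proof}
Put $f=\Delta z-\kappa$. Then $\int f=-4\pi\kappa$ and
\[
 z(x)=c+\frac1{2\pi}\int\log|x-x'|\,f(x')\,dx'.
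\]
Let $f_i$ be the restriction of $f$ to the set where $\rho=r_i$, and put $m_i=-\frac1{2\pi}\int f_i$. In the contribution of $f_i$, replace the kernel by $\log(r_i(x)+\eps)$, and its gradient by $\nabla G_i(x)$. After scaling lengths by $\eps$, the errors are controlled by the planar integrals
\[
 \int\Bigl|\log\frac{|x-x'|}{|x|+1}\Bigr|\frac{dx'}{(|x'|+1)^3},\qquad
 \int\Bigl|\frac{x-x'}{|x-x'|^2}-\frac x{|x|^2}\Bigr|\frac{dx'}{(|x'|+1)^3}.
\]
Splitting at $|x'|=|x|/2$ shows that the first is bounded, and that the second is at most $C|x|^{-2}\log(2+|x|)$ for $|x|\geq1$.
\end{proof}

Let $K$ be a Killing field of $\Sph^2$. It is also a Killing field of $g_\alpha$. Its flux through the part of a minimal graph above a circle $\{r_i=r\}$ is
\begin{equation}\label{eq:force}
 \Phi_i(K)=\int_{\{r_i=r\}}e^{2\alpha y}\Bigl(W\,K\cdot n-\frac{\partial_Ky\,\partial_ny}W\Bigr),\qquad n=-\nabla r_i.
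\end{equation}
It does not depend on $r$, as long as the graph is defined over the intervening annulus.

\begin{lemma}\label{lem:force}
Consider a sequence with $\eps\to0$ and $d/\eps\to\infty$, where $d$ is the least distance between the points $p_i$. Let $y$ solve \eqref{eq:graph2} on $\{\rho\geq C\eps\}$, with $\alpha y\to0$ uniformly. Suppose that for constants $\mu_k$ and each small fixed $\tau>0$,
\[
 \nabla y=-\eps\sum\mu_k\nabla G_k+o(\eps/d)\quad\text{on }\{r_i=\tau d\}.
\]
Then $\Phi_i(K)=2\pi\eps^2\mu_i\sum_{k\neq i}\mu_k\,\partial_KG_k(p_i)+o(\eps^2/d)$.
\end{lemma}

\begin{proof}
Evaluate \eqref{eq:force} at $r=\tau d$. We have $\int K\cdot n=0$ on this circle, and $y$ oscillates by $O(\eps)$ on it. Hence
\[
 \Phi_i(K)=\int_{\{r_i=r\}}\bigl(\tfrac12|\nabla y|^2K\cdot n-\partial_Ky\,\partial_ny\bigr)+O(\eps^2r)+o(\eps^2/d).
\]
Insert the expansion of $\nabla y$, and write $\mathbf a=\sum_{k\neq i}\mu_k\nabla G_k(p_i)$. The term quadratic in $\nabla G_i$ is a multiple of $\int K\cdot n$ and vanishes. The cross terms give $(-\pi+3\pi)\eps^2\mu_i\,\mathbf a\cdot K(p_i)$, up to $O(\tau\eps^2/d)$. The remaining term is $O(\tau\eps^2/d)$. Since $\Phi_i(K)$ is independent of $\tau$, the lemma follows.
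\end{proof}

We shall also use an elementary fact. If $z_k$ are at least two distinct points of $\R^2$ and $\mu_k>0$, then
\begin{equation}\label{eq:extreme}
 \sum_{k\neq i}\mu_k\frac{z_i-z_k}{|z_i-z_k|^2}\neq0
\end{equation}
when $z_i$ is a vertex of their convex hull. After rescaling by the least distance, this shows that critical points of $\En$ cannot approach a collision. So the critical set of $\En$ is compact, as stated in the introduction.

\subsection{The shape of an arbitrary solution}

\begin{proposition}\label{prop:shape}
Let $\Sigma\in\Sol_\alpha$ run through a sequence with $\alpha\to0$, and put $p=P(\Sigma)$. Along a subsequence the following hold.
\begin{enumerate}
\item The configuration $p$ converges in $\Conf_b$ to a critical point of $\En$.
\item After scaling by $\eps^{-1}$ about $(p_i,0)$, the surface converges smoothly on compact sets to the unit half-catenoid.
\item For some fixed $R$, on $\{\rho\geq R\eps\}$ we have $|\nabla^ky|\leq C_k\eps\rho^{-k}$ for all $k\geq1$, and
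\[
 \frac\rho\eps\Bigl|\nabla y+\eps\sum\nabla G_i\Bigr|\leq o(1)+C(\eps/\rho)^{1/2}.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: derivative bounds.} By \eqref{eq:flux}, $|\partial\Sigma|\leq2\pi b\eps$. The convex discs $D_i$ therefore lie in $\{\rho\leq\pi b\eps\}$. The positive Jacobi field $e^{\alpha t}u$ makes the interior of $\Sigma$ stable. Schoen's estimate \cite{S1} then gives $|\mathrm{II}|\leq C/\rho$ where $\rho\geq4\pi b\eps$.

If $|\nabla y|\geq1$ at such a point, then $|\nabla y|\geq\frac12$ on a piece of $\Sigma$ of area at least $c\rho^2$ and height at most $\rho$. By \eqref{eq:flux} this forces $\rho\leq C\eps$. So $|\nabla y|\leq1$ on $\{\rho\geq R\eps\}$ for a fixed $R$.

Let $\mathsf M$ be the maximum of $\rho|\nabla y|$ on this set. If it is attained where $\rho\leq2R\eps$, then $\mathsf M\leq2R\eps$. Otherwise let $B$ be the disc of radius $\rho/2$ about a maximum point. The oscillation of $y$ on $B$ is at most $C\mathsf M$, so \eqref{eq:flux} gives $\int_B|\nabla y|^2\leq C\eps\mathsf M$. The interior gradient estimate for \eqref{eq:graph} yields
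\[
 \mathsf M\leq C(\eps\mathsf M)^{1/2}+C\eps.
\]
In both cases $\mathsf M\leq C\eps$. Schauder estimates give the higher derivative bounds, after increasing $R$.

\emph{Step 2: limits at scale $\eps$.} Pass to a subsequence along which each ratio $|p_i-p_k|/\eps$ converges in $[0,\infty]$. Group the indices into \emph{clusters}, two indices being in the same cluster when this limit is finite. Rescale by $\eps^{-1}$ about $(p_i,0)$ and apply Proposition~\ref{prop:local} in the half-space. Let $S$ be a limit component that contains a limit point of a boundary curve of the cluster.

Suppose that $S$ is not the boundary plane. Then $\partial S$ is nonempty and has finite length, so $S$ is not vertical. By \eqref{eq:vertical} the convergence to $S$ is smooth. Reflection gives a complete embedded minimal surface of finite total curvature in $\R^3$, whose ends are planar or catenoidal. Outside a large vertical cylinder, Step~1 shows that $S$ is a single graph whose gradient tends to zero. The reflected surface thus has two ends, and it is a catenoid by Schoen's theorem \cite{S2}.

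So $S$ is either the boundary plane or a half-catenoid with vertical axis. In either case it contains the limit of the exterior graph, and so each cluster has just one such component. Put $\mu_i=0$ in the first case. In the second, let $\mu_i>0$ be the neck radius. Smooth convergence then shows that the cluster consists of the index $i$ alone, and that the neck is centred at the origin. In both cases $y=O(\eps)$ on $\{R\eps\leq\rho\leq2R\eps\}$.

\emph{Step 3: every cluster is a neck.} Let $z=\chi y$, where $\chi$ is a cutoff at scale $\eps$ that vanishes on $\{\rho\leq R\eps\}$ and equals one on $\{\rho\geq2R\eps\}$. By \eqref{eq:graph2} and Steps~1 and~2,
\[
 |\Delta z-2\alpha|\leq C\eps^3(\rho+\eps)^{-4}.
\]
Apply Lemma~\ref{lem:potential} with one point from each cluster. Comparing \eqref{eq:potgrad} with the limits in Step~2, at large rescaled distance, gives $m_i/\eps\to\mu_i$. Since $\sum m_i=4\alpha=b\eps$, some $\mu_k$ is positive.

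Suppose that some $\mu_i$ vanishes. Choose representatives $i,k$ with $\mu_i=0<\mu_k$ whose distance $\ell$ is least. As $z(p_i)=z(p_k)=0$, estimate \eqref{eq:pot} gives
\[
 \sum_l m_l\log\frac{r_l(p_i)+\eps}{r_l(p_k)+\eps}=O(\eps).
\]
The term $l=k$ equals $m_k\log(1+\ell/\eps)$. Any other term with $\mu_l>0$ is at least $-m_l\log2$, because $r_l(p_k)\leq r_l(p_i)+\ell\leq2r_l(p_i)$. A term with $\mu_l=0$ is $o(\eps)\log(1+\ell/\eps)$. Since $\ell/\eps\to\infty$, this is a contradiction. Hence there are $b$ clusters and all $\mu_i$ are positive.

\emph{Step 4: balancing.} The conormal of $\Sigma$ along $\Gamma_i$ is vertical, so $\Phi_i(K)=0$ for every $K$. By \eqref{eq:pot}, $y=O(\eps|\log\eps|)$. Together with \eqref{eq:potgrad}, this verifies the hypotheses of Lemma~\ref{lem:force}. Thus
\begin{equation}\label{eq:balance}
 \sum_{k\neq i}\mu_k\nabla G_k(p_i)=o(1/d)\qquad\text{for every }i.
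\end{equation}
If $d\to0$, rescaling by $d^{-1}$ about a closest pair contradicts \eqref{eq:extreme}. So a subsequence of the configurations $p$ converges in $\Conf_b$.

Now \eqref{eq:pot} at $p_i$ reads $m_i\log\eps=c+O(\eps)$. The numbers $\mu_i$ are therefore equal, and as their sum is $b$ they all equal one. This proves (2) and (3), and \eqref{eq:balance} gives (1).
\end{proof}

\section{Reduction to the centres}\label{sec:reduction}

We now construct, for every $p\in\K$, a surface that is stationary among surfaces with centres $p$. All estimates are uniform in $p\in\K$, and all choices commute with rotations.

\subsection{Model surfaces}

Let $y_p=c-\eps\sum a_kG_k$. Choose the constants so that $\sum a_k=b$ and so that each function
\[
 h_i=y_p+\eps a_i\log(2r_i/\eps),
\]
which is smooth near $p_i$, vanishes at $p_i$. For small $\eps$ this linear system has a unique solution, and
\[
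 a_i=1+O(|\log\eps|^{-1}).
\]
Away from the points $p_i$ we have $\Delta y_p=2\alpha$. Near $p_i$ all derivatives of $h_i$ are $O(\eps)$.

Fix $r_0$ so that the discs $\{r_i\leq2r_0\}$ are disjoint. Let $\zeta$ be a cutoff that vanishes on $[0,2]$ and equals one on $[3,\infty)$. Define
\[
 y^0=-\eps a_i\arcosh(r_i/\eps)+\zeta(r_i/\eps)h_i\qquad\text{for }\eps\leq r_i\leq r_0.
\]
On $r_0\leq r_i\leq2r_0$ this expression differs from $y_p$ by $O(\eps^3)$. Cut off the difference there, and put $y^0=y_p$ elsewhere. The graph $\Sigma^0_p$ of $y^0$ is a smooth surface with centres $p$ that meets $\partial M$ orthogonally. Its necks, scaled by $\eps^{-1}$, converge smoothly to \eqref{eq:cat}.

Choose a transverse unit field $\xi$ along $\Sigma_p^0$ that is normal on $\{\rho\leq3\eps\}$, equals $\partial_t$ on $\{\rho\geq4\eps\}$, and converges smoothly on the rescaled necks. For a function $v$ on $\Sigma^0_p$, let $\Sigma_{p,v}$ be the image of $\exp^{\bar g}(v\xi)$. Its boundary lies in $\partial M$, and over $\{\rho\geq4\eps\}$ it is the graph of $y^0+v$.

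Fix $0<\gamma<1$. Let $|\cdot|_{k,\gamma}$ denote the H\"older norms on $\Sigma_p^0$ in the scale-invariant metric $\rho^{-2}\bar g$. Set
\[
 \|f\|_Y=\eps^{-2}|\rho^3f|_{0,\gamma},\qquad
 \|v\|_X=\eps^{-1}\Bigl(\sup_{\rho\leq5\eps}|v|+|dv|_{1,\gamma}\Bigr)+\|\Delta v\|_{Y(\rho\geq4\eps)},
\]
where $\Delta$ is the Laplacian of $\Sph^2$. Thus $\|v\|_X\leq1$ implies $|\nabla v|\leq C\eps/\rho$. For fixed $\eps$, these norms are equivalent to those of $C^{0,\gamma}$ and $C^{2,\gamma}$.

For $\lambda=(\lambda_i)$ with $\lambda_i\in p_i^\perp$, define
\begin{equation}\label{eq:system}
 \mathcal F_p(v,\lambda)=\Bigl(\mathcal H,\ \ \bigl(u-\eps^{-1}\lambda_i\cdot x\bigr)\big|_{\Gamma_i},\ \ \eps^{-3}\int_{D_i}\bigl(x-(x\cdot p_i)p_i\bigr)\Bigr).
\end{equation}
All quantities are evaluated on $\Sigma_{p,v}$, and $\mathcal H$ is the $\bar g$-mean curvature minus $2\alpha u$. We measure the three components in $Y$, in $|\cdot|_{1,\gamma}$ and in the Euclidean norm. The last component vanishes when the centres are $p$. The first two are then the Lagrange multiplier equations for $\Ar$ under this constraint.

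\begin{lemma}\label{lem:estimates}
We have $\|\mathcal F_p(0,0)\|\to0$ as $\eps\to0$. The first two derivatives of $\mathcal F_p$ are uniformly bounded on a ball of fixed radius. On $\{\rho\geq4\eps\}$, the linearisation of $\mathcal H$ at zero satisfies
\begin{equation}\label{eq:linear}
 D\mathcal H(v)=\Delta v+O(\eps^3\rho^{-4})\|v\|_X,
\end{equation}
with the corresponding H\"older bound.
\end{lemma}

\begin{proof}
On $\{\rho\leq5\eps\}$ the first two claims follow from smooth convergence of the rescaled necks. On $\{\rho\geq4\eps\}$,
\[
 \mathcal H=W^{-1}\bigl(\Delta y-2\alpha-\mathcal N(y)\bigr),\qquad \mathcal N(y)=W^{-2}\nabla^2y(\nabla y,\nabla y).
\]
If $y=y^0+v$ and $\|v\|_X\leq1$, then $\mathcal N(y)$ and its first two variations are $O(\eps^3\rho^{-4})$. Also $W-1=O(\eps^2\rho^{-2})$, and $\Delta y-2\alpha$ is bounded in $Y$. This gives the derivative bounds and \eqref{eq:linear}.

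The function $-\eps\arcosh(r/\eps)$ solves $\Delta y=\mathcal N(y)$ in the Euclidean plane. In $y^0$, the factor $a_i$ causes an error $O(|a_i-1|\eps^3\rho^{-4})$. The term $h_i$, the curvature of $\Sph^2$ and the outer cutoff cause errors $O(\eps^3\rho^{-3})$. Both tend to zero in $Y$.
\end{proof}

\subsection{The linearised problem}

\begin{lemma}\label{lem:inverse}
For small $\eps$, the operator $D\mathcal F_p(0,0)$ has a uniformly bounded inverse.
\end{lemma}

\begin{proof}
This is a scalar elliptic problem of Robin type with $2b$ extra unknowns and $2b$ extra equations, so it has Fredholm index zero. It suffices to exclude a sequence with $\eps\to0$, $\|v\|_X+|\lambda|=1$ and $D\mathcal F_p(0,0)(v,\lambda)\to0$.

On the $i$th rescaled neck, the normal component of $\eps^{-1}v\xi$ subconverges to a function $\phi$ on \eqref{eq:cat}. It satisfies $|\phi|\leq C(1+s)$ and
\[
 \phi_{ss}+\phi_{\theta\theta}+2\sech^2s\,\phi=0,\qquad
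 \phi_s|_{s=0}=\lambda_i\cdot(\cos\theta,\sin\theta),\qquad
 \int_{s=0}\phi\,e^{\pm \mathrm i\theta}\,d\theta=0.
\]
In the Fourier mode $n\geq1$, the only solution of this growth is $(n+\tanh s)e^{-ns}$. At $s=0$ it has value $n$ and derivative $1-n^2$. The boundary condition removes the modes $n\geq2$ and gives $\lambda_i=0$. The integral condition removes the mode $n=1$. The mode $n=0$ is spanned by $\tanh s$ and $1-s\tanh s$, and the boundary condition leaves
\[
 \phi=c_i(1-s\tanh s).
\]

Let $z$ be $v$ cut off so that it vanishes on $\{\rho\leq4\eps\}$ and is unchanged on $\{\rho\geq5\eps\}$. Lemma~\ref{lem:potential} applies with $\kappa=0$, so $\sum m_i=0$. By \eqref{eq:potgrad}, $m_i/\eps\to c_i$. Since $z(p_i)=0$, estimate \eqref{eq:pot} gives $m_i\log\eps=c+O(\eps)$. The numbers $c_i$ are therefore equal, and so they all vanish.

Thus $\lambda\to0$, and by Schauder estimates $v/\eps\to0$ in $C^{2,\gamma}$ on compact parts of the rescaled necks. On $\{\rho\geq4\eps\}$, estimates \eqref{eq:potgrad} and \eqref{eq:linear} give
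\[
 \frac\rho\eps|\nabla v|\leq o(1)+C\Bigl(\frac\eps\rho\Bigr)^{1/2},\qquad
 \frac{\rho^3}{\eps^2}|\Delta v|\leq o(1)+C\frac\eps\rho,
\]
the second with its H\"older version. Combined with the convergence on the necks, these show that both left-hand sides tend to zero uniformly. Interior Schauder estimates now give $\|v\|_X\to0$, a contradiction.
\end{proof}

\subsection{The reduced area}

By Lemmas~\ref{lem:estimates} and~\ref{lem:inverse} and the contraction principle, there is a fixed $\delta>0$ with the following property. For small $\eps$, the map $\mathcal F_p$ has exactly one zero with $\|v\|_X+|\lambda|\leq\delta$. This zero has norm $o(1)$, and $D\mathcal F_p$ is invertible there. Denote the resulting surface by $\Sigma_p$. It is a nondegenerate critical point of $\Ar$ on $\{P=p\}$, and so it depends smoothly on $p$. Put
\[
 F_\alpha(p)=\Ar(\Sigma_p).
\]

\begin{proposition}\label{prop:reduction}
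The function $F_\alpha$ satisfies \eqref{eq:dF}, and for small $\alpha$
\[
 \Sol_\alpha=\{\Sigma_p: p\in\K,\ dF_\alpha(p)=0\}.
\]
\end{proposition}

\begin{proof}
Since $\Sigma_p$ is critical on a level set of $P$, we have
\begin{equation}\label{eq:chain}
 d\Ar=dF_\alpha\circ dP\qquad\text{at }\Sigma_p.
\end{equation}
Vary $\Sigma_p$ by $\chi K$, where $K$ is a Killing field and $\chi$ equals one on $\{r_i\leq r_0\}$ and vanishes on $\{r_i\geq2r_0\}$. This moves $p_i$ with velocity $K(p_i)$ and fixes the other centres. The part of the surface over $\{r_i\leq r_0\}$ moves isometrically, and the rest is minimal. So the first variation of area is the flux $\Phi_i(K)$. Lemma~\ref{lem:force} applies with all $\mu_k=1$ and gives \eqref{eq:dF}.

If $dF_\alpha(p)=0$, then $\Sigma_p$ is a free-boundary minimal surface by \eqref{eq:chain}. It is a graph over $\{\rho\geq4\eps\}$. On each neck $u$ vanishes at the boundary and is $C^1$-close to $\tanh s$. Hence $u\geq0$, and $\Sigma_p\in\Sol_\alpha$.

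Conversely, take any sequence $\Sigma\in\Sol_\alpha$ with $\alpha\to0$, and pass to a subsequence as in Proposition~\ref{prop:shape}. By part (1), eventually $p=P(\Sigma)\in\K$. By part (2), $\Sigma=\Sigma_{p,v}$, where $v/\eps\to0$ smoothly on compact parts of the rescaled necks. On $\{\rho\geq R\eps\}$ we have $v=y-y^0$, and part (3) and \eqref{eq:graph2} give
\[
 \frac\rho\eps|\nabla v|\leq o(1)+C(\eps/\rho)^{1/2},\qquad \Delta v=O(\eps^3\rho^{-4}),
\]
with the corresponding H\"older bound. As at the end of Lemma~\ref{lem:inverse}, it follows that $\|v\|_X\to0$. Since $\mathcal F_p(v,0)=0$, uniqueness gives $\Sigma=\Sigma_p$, and \eqref{eq:chain} gives $dF_\alpha(p)=0$. The sequence was arbitrary, so this holds for all of $\Sol_\alpha$ once $\alpha$ is small.
\end{proof}

\section{The index and the count}\label{sec:count}

At $\Sigma\in\Sol_\alpha$, the tangent space to the level set of $P$ is
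\[
 \mathcal T=\Bigl\{\phi:\int_{\Gamma_i}\phi\,\bigl(x-(x\cdot p_i)p_i\bigr)=0\ \text{ for all }i\Bigr\}.
\]

\begin{lemma}\label{lem:index}
For small $\alpha$, the restriction of $\Q$ to $\mathcal T$ has index $b$.
\end{lemma}

\begin{proof}
The Gauss map identifies the half-catenoid conformally with a punctured hemisphere $\Sph^2_+$. The rescaled form $\Q$ on a neck converges to
\[
 \int_{\Sph^2_+}\bigl(|\nabla\phi|^2-2\phi^2\bigr).
\]
This is negative on a rotationally symmetric logarithmic cutoff of the constant function. Transplant the cutoff to each neck, and add $o(1)$ multiples of two fixed compactly supported functions to meet the constraints. The resulting $b$ functions have disjoint supports, so the index is at least $b$.

Suppose that it exceeds $b$ along a sequence with $\alpha\to0$. Let $\Sigma^i$ be the part of $\Sigma$ where $\rho=r_i$. There is $\phi\in\mathcal T$ with
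\[
 \Q(\phi)<0,\qquad \int_\Sigma|\nabla\phi|^2=1,\qquad \int_{\Sigma^i}V\phi=0\quad\text{for all }i.
\]
Proposition~\ref{prop:shape} gives $0\leq V\leq C\eps^2\rho^{-4}$ and $\int_{\Sigma^i}V\geq c>0$. Let $\bar\phi_i$ be the mean of $\phi$ over $\Sigma^i\cap\{\rho\leq4\eps\}$. Apply the Poincar\'e inequality on successive dyadic annuli. The mean of $(\phi-\bar\phi_i)^2$ over the annulus of radius $2^k\eps$ is then at most $Ck$. It follows that $\bar\phi_i$ is bounded, and that
\[
 \int_{\{\rho\geq L\eps\}}V\phi^2\leq CL^{-2}\log L\qquad(L\geq4).
\]
So on the necks $\phi$ subconverges weakly to functions $\phi_i\in H^1(\Sph_+^2)$, with no loss in $\int V\phi^2$. The boundary term in \eqref{eq:Q} tends to zero. Therefore
\begin{equation}\label{eq:limitQ}
 \sum_i\int_{\Sph^2_+}|\nabla\phi_i|^2\leq1\leq2\sum_i\int_{\Sph^2_+}\phi_i^2 .
\end{equation}
Each $\phi_i$ has mean zero, and its first Fourier modes vanish on the equator. Separation of variables gives $\int|\nabla\phi_i|^2\geq6\int\phi_i^2$, which contradicts \eqref{eq:limitQ}.
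\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:thin}]
By Proposition~\ref{prop:reduction}, only \eqref{eq:index} remains. At a solution, the tangent space of the family $p\mapsto\Sigma_p$ is complementary to $\mathcal T$. Differentiating \eqref{eq:chain} shows that the two spaces are $\Q$-orthogonal, and that $\Q$ restricts on the first to the Hessian of $F_\alpha$. On $\mathcal T$ the form is nondegenerate, because $D\mathcal F_p$ is invertible. It has index $b$ there by Lemma~\ref{lem:index}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:all} and Proposition~\ref{prop:compact}, it suffices to compute $\deg\Sol_\alpha$ for one small $\alpha$.

The quotient $\K/\SO$ is a compact manifold with boundary, of dimension $2b-3$. It is a deformation retract of $\Conf_b/\SO$, by the gradient flow of $\En$. The latter space fibres over $\Conf_b/\mathrm{PSL}_2(\mathbb C)$ with fibre $\R^3$. Fixing three points and adding the others one at a time gives
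\[
 \chi(\K/\SO)=\prod_{k=3}^{b-1}(2-k)=(-1)^{b-3}(b-3)!.
\]
Choose a small invariant function $f$ such that $F_\alpha+f$ is Morse on the quotient. By \eqref{eq:dF}, the field $-\nabla(F_\alpha+f)$ points outwards along the boundary. The Poincar\'e--Hopf theorem gives
\[
 \sum(-1)^{\ind(F_\alpha+f)}=(-1)^{2b-3}\chi(\K/\SO)=(-1)^b(b-3)!.
\]
The functional $\Ar+f\circ P$ is a perturbation of the kind allowed in Section~\ref{sec:degree}, and $f\circ P$ is constant on the level sets of $P$. Its critical points near $\Sol_\alpha$ are therefore the surfaces $\Sigma_p$ with $p$ critical for $F_\alpha+f$. As in the preceding proof, they are nondegenerate modulo rotations and have index $b+\ind(F_\alpha+f)$. Thus $\deg\Sol_\alpha=(b-3)!$.

Suppose finally that all solutions in the ball are nondegenerate. By compactness there are finitely many orbits. The group $(\mathrm O(3)/\SO)\times S_b$ acts transitively on the labelled $\SO$-orbits within a congruence class $[\Sigma]$. Its stabiliser is isomorphic to $G_\Sigma$, because $\SO$ acts freely on labelled surfaces. Each class therefore contributes $2\,b!/|G_\Sigma|$ orbits, all of the same index. Dividing by $2\,b!$ gives \eqref{eq:mass}.
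\end{proof}

\section{Counting in spherical caps}

\begin{proof}[Proof of Theorem~\ref{thm:caps}]
Use the second family in \eqref{eq:psi}. Its metrics extend smoothly over the centre of the ball and depend smoothly on $q\in[0,1]$. By Lemma~\ref{lem:all} and Theorem~\ref{thm:main}, it suffices to show that the solutions form a compact set over this interval.

Let $q_j\to q$, and apply Proposition~\ref{prop:local} in the closed ball to solutions $\Sigma_j$, using Lemma~\ref{lem:bounds}. A properly embedded limit component is unstable, as the constant test function shows. It therefore has multiplicity one.

It remains to exclude convergence to the boundary sphere, which can occur only if $q=1$. In that case the depth $w=-y>0$ tends smoothly to zero away from finitely many points of $\Sph^2$. Since $\psi'(t)\geq\tanh(-t)$, equation \eqref{eq:graph} gives
\[
 -\diver\frac{\nabla w}W\geq\frac{2\tanh w}W\geq w
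\]
for large $j$, on any compact set that avoids these points. Multiply by $\phi^2/w$ and integrate by parts. This gives $\int\phi^2\leq\int|\nabla\phi|^2$ for every $\phi$ supported away from the points. A logarithmic cutoff of the constant function violates this inequality.

The convergence is therefore smooth, and the limit is again a solution by Lemma~\ref{lem:all}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:closed}]
Such a surface meets the equator orthogonally, because it is embedded and symmetric. Its two halves are connected by \cite{R}. Each has Euler characteristic $1-g$ and $g+1$ boundary curves, and so has genus zero. Conversely, reflecting a genus-zero solution in the hemisphere with $g+1$ boundary curves gives such a surface. Even variations of the closed surface correspond to free-boundary variations of one half. Apply Theorem~\ref{thm:caps} with $\vartheta=\pi/2$ and $b=g+1$.
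\end{proof}

\begin{thebibliography}{KKMS}

\bibitem[ACS]{ACS} L.~Ambrozio, A.~Carlotto and B.~Sharp, \emph{Compactness analysis for free boundary minimal hypersurfaces}, Calc. Var. Partial Differential Equations \textbf{57} (2018).

\bibitem[CO]{CO} H.~Chen and B.~Osting, \emph{A spectral zoo of genus-zero free boundary minimal surfaces with many boundary components}, arXiv:2611.31936.

\bibitem[CG]{CG} O.~Chodosh and M.~Gianocca, preprint on the first Steklov eigenvalue of embedded free boundary minimal surfaces of genus zero, 2026.

\bibitem[CS]{CS} H.~I. Choi and R.~Schoen, \emph{The space of minimal embeddings of a surface into a three-dimensional manifold of positive Ricci curvature}, Invent. Math. \textbf{81} (1985).

\bibitem[FPZ]{FPZ} A.~Folha, F.~Pacard and T.~Zolotareva, \emph{Free boundary minimal surfaces in the unit 3-ball}, Manuscripta Math. \textbf{154} (2017).

\bibitem[FL]{FL} A.~Fraser and M.~Li, \emph{Compactness of the space of embedded minimal surfaces with free boundary in three-manifolds with nonnegative Ricci curvature and convex boundary}, J. Differential Geom. \textbf{96} (2014).

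\bibitem[FS]{FS} A.~Fraser and R.~Schoen, \emph{Sharp eigenvalue bounds and minimal surfaces in the ball}, Invent. Math. \textbf{203} (2016).

\bibitem[GJ]{GJ} M.~Gr\"uter and J.~Jost, \emph{Allard type regularity results for varifolds with free boundaries}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) \textbf{13} (1986).

\bibitem[K]{K} N.~Kapouleas, \emph{Minimal surfaces in the round three-sphere by doubling the equatorial two-sphere, I}, J. Differential Geom. \textbf{106} (2017).

\bibitem[KKMS]{KKMS} M.~Karpukhin, R.~Kusner, P.~McGrath and D.~Stern, \emph{Embedded minimal surfaces in $\Sph^3$ and $\B^3$ via equivariant eigenvalue optimization}, preprint, 2024.

\bibitem[KM]{KM} R.~Kusner and P.~McGrath, \emph{On Steklov eigenspaces for free boundary minimal surfaces in the unit ball}, Amer. J. Math. \textbf{146} (2024).

\bibitem[LM]{LM} V.~Lima and A.~Menezes, \emph{A two-piece property for free boundary minimal surfaces in the ball}, Trans. Amer. Math. Soc. \textbf{374} (2021).

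\bibitem[MNS]{MNS} D.~M\'aximo, I.~Nunes and G.~Smith, \emph{Free boundary minimal annuli in convex three-manifolds}, J. Differential Geom. \textbf{106} (2017).

\bibitem[NZ]{NZ} K.~Naff and J.~J. Zhu, preprint on free boundary and capillary minimal surfaces in spherical caps, as cited in \cite[Section~9]{PZ}.

\bibitem[N]{N} J.~C.~C. Nitsche, \emph{Stationary partitioning of convex bodies}, Arch. Rational Mech. Anal. \textbf{89} (1985).

\bibitem[OKO]{OKO} \'E.~Oudet, C.-Y. Kao and B.~Osting, \emph{Computation of free boundary minimal surfaces via extremal Steklov eigenvalue problems}, ESAIM Control Optim. Calc. Var. \textbf{27} (2021).

\bibitem[PZ]{PZ} D.~Parise and J.~J. Zhu, \emph{Uniqueness of free boundary minimal annuli}, arXiv:2609.17512.

\bibitem[R]{R} A.~Ros, \emph{A two-piece property for compact minimal surfaces in a three-sphere}, Indiana Univ. Math. J. \textbf{44} (1995).

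\bibitem[S1]{S1} R.~Schoen, \emph{Estimates for stable minimal surfaces in three-dimensional manifolds}, Ann. of Math. Stud. \textbf{103}, Princeton University Press, 1983.

\bibitem[S2]{S2} R.~Schoen, \emph{Uniqueness, symmetry, and embeddedness of minimal surfaces}, J. Differential Geom. \textbf{18} (1983).

\bibitem[T]{T} M.~Traizet, \emph{An embedded minimal surface with no symmetries}, J. Differential Geom. \textbf{60} (2002).

\bibitem[W1]{W1} B.~White, \emph{The space of $m$-dimensional surfaces that are stationary for a parametric elliptic functional}, Indiana Univ. Math. J. \textbf{36} (1987).

\bibitem[W2]{W2} B.~White, \emph{The space of minimal submanifolds for varying Riemannian metrics}, Indiana Univ. Math. J. \textbf{40} (1991).

\end{thebibliography}

\end{document}
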